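\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\fA}{{\mathfrak A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Fluctuations on convex bodies]{\bf Rakhmanov's Theorem and Fluctuations of Vandermonde Ensembles on Convex Bodies}
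\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction.}\label{sec:intro}

In \cite{BL}, Bloom and Levenberg recover the pluripotential energy of a probability measure $\mu$ on a compact convex set $H\subset\CC^n$ from the size of the Vandermonde determinant $VDM_d$ at configurations close to $\mu$. Their motivation comes from random matrices. If points $a_1,\dots,a_s\in H$ are drawn with density proportional to $|VDM_d|^2$ with respect to a measure $\nu$, then as $d\to\infty$ they distribute according to the equilibrium measure $\mu_{eq}(H)$, and the energy governs their large deviations (\cite{Ber2}, \cite{BL2}). The next question is how the points {\it fluctuate} about $\mu_{eq}(H)$.

On an interval, two classical theorems give the answer. Rakhmanov's theorem (\cite{Ra}, \cite{MNT}) says that the recurrence coefficients of the orthogonal polynomials of $\nu$ have universal limits as soon as $\nu$ has positive density almost everywhere. The strong Szeg\H o theorem, in the forms due to Johansson \cite{Jo} and Breuer and Duits \cite{BD}, says that $\sum_j f(a_j)$ is asymptotically Gaussian, the variance being the square of an $H^{1/2}$ norm of $f$.

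We prove both theorems for {\it every convex body $H\subset \RR^n$, in every dimension, and every measure $\nu$ on $H$ with positive density almost everywhere}. The limits are expressed by an explicit probability measure $\sigma_H$ on the ellipses inscribed in $H$. Theorem \ref{rakh} says that the matrix coefficients in the three-term recurrence converge in joint distribution to the Fourier coefficients of a $\sigma_H$-random ellipse. Theorem \ref{clt} says that $\sum_jf(a_j)$ is asymptotically Gaussian, and that its normalized variance tends to the mean square $H^{1/2}$ norm of $f$ along these ellipses. The same formula holds through the whole range of moderate deviations. As a result it gives the second variation of the weighted transfinite diameter, and of the energy of \cite{BL}, at equilibrium (Corollary \ref{hess}).

In several variables, Berman \cite{Ber1} proved a central limit theorem in the complex setting, where $\nu$ is a volume form and correlations have short range. In the real setting they have long range, and the variance depends on the global shape of $H$. A theorem of Soshnikov \cite{So} gives a Gaussian limit once the variance is known to grow, so the main problem is to find the variance. The closest result we know is that of Bardenet and Hardy \cite{BH}, who treat product measures on a cube (with another ordering of the monomials) by means of the one-variable recurrences. Berman and Ortega-Cerd\`a \cite{BO} proved off-diagonal bounds for the reproducing kernel. For its local asymptotics, see \cite{KL} and \cite{Hu}. We know of no earlier version of Rakhmanov's theorem, or formula for the variance, for a general convex body, even when $\nu$ is Lebesgue measure. Our formula has the same shape as the one Guillemin and Okikiolu \cite{GO} found for Zoll operators, with ellipses in place of closed geodesics. Here, however, neither $H$ nor $\nu$ has any smoothness, and no pseudodifferential calculus is available.

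Section \ref{sec:back} contains the statements. Section \ref{sec:basic} treats inscribed ellipses, which were introduced into this subject by Sarantopoulos \cite{Sa}; we rely on the formula of Burns, Levenberg, Ma'u and R\'ev\'esz \cite{BLMR} for $\mu_{eq}(H)$. In Section \ref{sec:wave} we locate the polynomials of degree at most $d$ in phase space. As in \cite{Ber1}, this is done by matching a pointwise bound with a dimension count. The heart of the paper is Section \ref{sec:proof}. Briefly, the phase space picture determines the flux from degree $d$ to degree $d+1$, convexity limits the speed at which flux can be carried, and the number of orthogonal polynomials of degree $d$ is only just enough to carry it. This forces every state to move on an extremal ellipse. Two devices are borrowed from the spectral theory of Jacobi matrices: right limits (cf., \cite{Re}) and slowly varying test sequences (cf., \cite{DHKS}). We deduce the fluctuation results in Section \ref{sec:app} and discuss examples and hypotheses in Section \ref{sec:finalcom}.

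\section{Background and main results.}\label{sec:back}

Throughout, $H\subset\RR^n\subset\CC^n$ is a convex body, i.e., a compact convex set whose interior $H^o$ in $\RR^n$ is nonempty. Let ${\mathcal P}_d$ be the space of complex polynomials of degree at most $d$, and put
$$s=s(d):=\dim{\mathcal P}_d=\binom{d+n}{n},\qquad r=r(d):=s(d)-s(d-1)\sim\frac{d^{n-1}}{(n-1)!}.$$
For ${\bf a}\in H^s$, let $VDM_d({\bf a})$ be the determinant of the monomials of degree at most $d$ evaluated at $a_1,\dots,a_s$. For a continuous weight $w=e^{-Q}>0$ we use the normalized weighted transfinite diameter of \cite{BL},
$$\bar\delta^w(H):=\lim_{d\to\infty}\max_{{\bf a}\in H^s}\bigl(|VDM_d({\bf a})|\,w(a_1)^d\cdots w(a_s)^d\bigr)^{1/ds},$$
and write $\bar\delta(H)$ if $Q\equiv0$. We denote by $V_H$ the pluricomplex Green function of $H$, and by $\mu_{eq}(H)=(dd^cV_H)^n$ and $\mu_{eq}(H,Q)$ the unweighted and weighted equilibrium measures, normalized to have mass one. The dot product on $\CC^n$ is bilinear, and inner products are linear in the first variable.

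An {\it ellipse} is a curve
\begin{equation}\label{ell}
\gamma(\theta)=b+ce^{i\theta}+\bar ce^{-i\theta}=\gamma(0)+\gamma'(0)\sin\theta+\gamma''(0)(1-\cos\theta)
\end{equation}
with $b\in\RR^n$ and $c\in\CC^n$. Segments and points are allowed. We identify $\gamma$ with $(b,c)$. The ellipses contained in $H$ form a compact convex set $\cE$. For $x\in H$ and $\xi\in\RR^n$ define
\begin{equation}\label{ham}
h(x,\xi):=\max\{\xi\cdot\gamma'(0):\gamma\in\cE,\ \gamma(0)=x\}.
\end{equation}
This function is concave and uppersemicontinuous in $x$, and it is a norm in $\xi$ when $x\in H^o$. Let
$$\Omega_x:=\{\xi:h(x,\xi)<1\},\qquad \Omega:=\{(x,\xi):x\in H^o,\ \xi\in\Omega_x\}.$$
Theorems 1.1 and 4.1 of \cite{BLMR} state that $\mu_{eq}(H)$ puts no mass on $\partial H$ and that
\begin{equation}\label{blmr}
\mu_{eq}(H)=\frac{n!}{(2\pi)^n}\vol(\Omega_x)\,dx\ \hbox{ on }H^o;\quad\hbox{hence}\quad\vol(\Omega)=\frac{(2\pi)^n}{n!}.
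\end{equation}
We will see in Lemma \ref{face} that for almost every $z=(x,\xi)$ the maximum in (\ref{ham}) is attained by a single ellipse $\gamma_z$.

\begin{definition}
Let $\sigma_H$ be the law of $\gamma_z$ when $z$ is uniformly distributed in $\Omega$. For a real Lipschitz function $f$ on $H$, let
$$\cD_H(f):=\int_{\cE}\ \sum_{k\geq1}k\,|\widehat{f\circ\gamma}(k)|^2\,d\sigma_H(\gamma),$$
where $\hat u(k)=\frac1{2\pi}\int_0^{2\pi}u(\theta)e^{-ik\theta}d\theta$.
\end{definition}

If $\cD_H(f)=0$, then $\nabla f(x)\cdot\gamma_z'(0)=0$ for almost every $z$, and by Lemma \ref{face} this forces $f$ to be constant.

Let $\nu=\nu'dx+\nu_{sing}$ be a finite positive measure on $H$. Our only assumption on it is
\begin{equation}\label{ET}
\nu'>0\ \hbox{ almost everywhere on }H.
\end{equation}
It is useful to let the measure change a little with $d$. We call a sequence $g_d\in C(H)$ {\it slowly varying} if there are $\tilde g_d\in C^2(\RR^n)$ with
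$$\|g_d-\tilde g_d\|_H\to0\quad\hbox{and}\quad\|\tilde g_d\|_{C^2(H)}=o(d),$$
and we put $\nu_d:=e^{-2g_d}\nu$. The main case is $g_d\equiv0$.

In $L^2(\nu_d)$, let $P_k$ be the orthogonal projection onto ${\mathcal P}_k$ and let $\Pi_k:=P_k-P_{k-1}$, with $P_k=0$ for $k<0$. Let $X=(X_1,\dots,X_n)$ be the operators of multiplication by the coordinates. The three-term recurrence (cf., \cite{DX}) reads
$$X=A+B+A^*,\qquad A:=\sum_k\Pi_{k+1}X\Pi_k,\quad B:=\sum_k\Pi_kX\Pi_k.$$
Thus $A$ and $B$ are $n$-tuples of operators, bounded uniformly in $d$, whose blocks are the recurrence matrices. Our main result is the following.

\begin{theorem}\label{rakh}
Let $H\subset\RR^n$ be a convex body, let $\nu$ satisfy (\ref{ET}), and let $(g_d)$ be slowly varying. For every $k\in\ZZ$ and every polynomial $q$ in $3n$ noncommuting variables,
\begin{equation}\label{mainlim}
\lim_{d\to\infty}\frac1r\tr\bigl(\Pi_{d+k}\,q(A,B,A^*)\bigr)=\int_{\cE}q(c,b,\bar c)\,d\sigma_H(b,c).
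\end{equation}
\end{theorem}

For $H=[-1,1]$ we have $r=1$, $b=0$ and $|c|=1/2$, so this is Rakhmanov's theorem. In general, the recurrence matrices asymptotically commute. The eigenvalues of the $d$-th block of $B_l$ distribute like $b_l$, and the singular values of the $d$-th block of $A_l$ like $|c_l|$. Taking for $q$ a polynomial in $A+B+A^*$ and using (\ref{blmr}), we see that the orthonormal polynomials $p_\alpha$ of $\nu$ {\it of a single degree} satisfy
\begin{equation}\label{layer}
\frac1r\sum_{|\alpha|=d}|p_\alpha|^2\,d\nu\to\mu_{eq}(H)\quad\hbox{weak-}*.
\end{equation}

Now give $H^s$ the probability measure proportional to $|VDM_d({\bf a})|^2d\nu(a_1)\cdots d\nu(a_s)$, and let $S_d(f):=\sum_{j=1}^sf(a_j)$.

\begin{theorem}\label{clt}
Let $H\subset\RR^n$ be a convex body, let $\nu$ satisfy (\ref{ET}), and let $f$ be real and Lipschitz on $H$. Then $r^{-1}\Var S_d(f)\to\cD_H(f)$, and
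\begin{equation}\label{mgf}
\log\EE\exp\bigl(t_d\,[S_d(f)-\EE S_d(f)]\bigr)=\tfrac12t_d^2\,r\,\bigl(\cD_H(f)+o(1)\bigr)
\end{equation}
for all real sequences $t_d=o(\sqrt d)$. If $f\in C^2(\RR^n)$, this holds for all $t_d=o(d)$.
\end{theorem}

The choice $t_d=t/\sqrt r$ gives the central limit theorem
$$\frac{S_d(f)-\EE S_d(f)}{\sqrt r}\to N\bigl(0,\cD_H(f)\bigr)\quad\hbox{in distribution}.$$
The choice $t_d=1$ gives the strong Szeg\H o theorem for the compression of $e^f$ to ${\mathcal P}_d\subset L^2(\nu)$:
$$\log\det(P_de^fP_d)=\tr(P_df)+\tfrac12r\,\cD_H(f)+o(d^{n-1}).$$

Large deviations correspond to $t_d$ of order $d$, so (\ref{mgf}) reaches up to the scale studied in \cite{BL}. The functional $W$ of that paper is given by
\begin{equation}\label{BLthm}
\log W(\mu)=\inf_{w=e^{-Q}}\Bigl[\log\bar\delta^w(H)+\int_HQ\,d\mu\Bigr],
\end{equation}
where $Q$ runs over $C(H)$, and for $\mu=\mu_{eq}(H,Q)$ the infimum is attained at $Q$ (\cite{BL}, Theorem 2.2 and Section 4). Up to normalization, $-\log W(\mu)$ is the pluripotential energy of $\mu$.

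\begin{corollary}\label{hess}
Let $f\in C^2(\RR^n)$ be real and let $w_t=e^{-tf}$. As $t\to0$,
\begin{align*}
\log\bar\delta^{w_t}(H)&=\log\bar\delta(H)-t\int_Hf\,d\mu_{eq}(H)+nt^2\,\cD_H(f)+o(t^2),\\
\log W\bigl(\mu_{eq}(H,tf)\bigr)&=\log W\bigl(\mu_{eq}(H)\bigr)-nt^2\,\cD_H(f)+o(t^2).
\end{align*}
\end{corollary}

\section{Elementary properties of inscribed ellipses.}\label{sec:basic}

Given $z=(x,\xi)$ with $x\in H^o$ and $\xi\neq0$, choose a supergradient $\beta$ of the concave function $h(\cdot,\xi)$ at $x$, and define an affine function on the space of all ellipses by
\begin{equation}\label{Rdef}
R(\gamma):=h(x,\xi)+\beta\cdot(\gamma(0)-x)-\xi\cdot\gamma'(0).
\end{equation}
Then $R\geq0$ on $\cE$, and $R$ vanishes at the maximizers in (\ref{ham}). Since $h(\cdot,\xi)\geq0$ on $H$,
\begin{equation}\label{beta}
|\beta|\leq h(x,\xi)/\dist(x,\partial H).
\end{equation}

\begin{lemma}\label{cert}
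There are finitely many angles $\theta_j\in(0,2\pi)$ and nonzero affine functions $\ell_j$, nonnegative on $H$, such that
\begin{equation}\label{Rsum}
R(\gamma)=\sum_j\ell_j(\gamma(\theta_j))\quad\hbox{for every ellipse }\gamma.
\end{equation}
They satisfy
\begin{equation}\label{rel}
\sum_j\ell_j(x)=h(x,\xi),\quad\sum_j\sin\theta_j\,\nabla\ell_j=-\xi,\quad\sum_j(1-\cos\theta_j)\nabla\ell_j=0.
\end{equation}
\end{lemma}

\begin{proof}
Consider the affine functions $\gamma\mapsto\ell(\gamma(\theta))$, where $\theta\in\RR$, $\ell\geq0$ on $H$ and $\ell(x)=1$. They form a compact set, which contains the constant $1$, and $\cE$ is the set where all of them are nonnegative. They all equal $1$ at the constant ellipse $x$, so the convex cone they generate is closed. By the separation theorem, this cone contains every affine function which is nonnegative on $\cE$. This gives (\ref{Rsum}).

At a maximizer in (\ref{ham}) every term of (\ref{Rsum}) vanishes. Since $\ell_j(x)>0$, no $\theta_j$ is $0$ modulo $2\pi$. To get (\ref{rel}), substitute the second expression of (\ref{ell}) in (\ref{Rsum}) and compare with (\ref{Rdef}).
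\end{proof}

\begin{lemma}\label{face}
The following hold for almost every $z=(x,\xi)\in H^o\times\RR^n$.
\begin{enumerate}
\item There is a unique maximizer $\gamma_z$ in (\ref{ham}), and $\gamma_z'(0)=\nabla_\xi h(x,\xi)$.
\item There is an affine map $\Lambda:\RR^n\to\CC^n$ such that $c=\Lambda(\gamma(0))$ for every $\gamma=(b,c)\in\cE$ with $R(\gamma)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The norm $h(x,\cdot)$ is differentiable at almost every $\xi$, and then every maximizer has velocity $\nabla_\xi h(x,\xi)$ at $\theta=0$. Two distinct maximizers would therefore have the form $\gamma\pm(1-\cos\theta)v$ with $v\neq0$. We claim that $\gamma\pm\epsilon(\sin\theta)v\in\cE$ for small $\epsilon>0$. Near $\theta=0$ this holds because $x\in H^o$, and elsewhere because $\epsilon|\sin\theta|\leq1-\cos\theta$. The average of these two ellipses is the maximizer $\gamma$, so both are maximizers. Their velocities differ, a contradiction.

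(2) Let ${\mathcal F}:=\{\gamma\in\cE:R(\gamma)=0\}$. The map $\gamma\mapsto\gamma(0)$ sends ${\mathcal F}$ onto the convex set
$$C_z:=\{y\in H:h(y,\xi)=h(x,\xi)+\beta\cdot(y-x)\}.$$
We use a theorem of Larman (\cite{La}; see also \cite{CD}): {\it the union of the relative boundaries of the proper faces of a convex body in $\RR^{n+1}$ has $n$-dimensional measure zero}. Applied to the body $\{(y,t):y\in H,\ -1\leq t\leq h(y,\xi)\}$, it shows that for each $\xi$, almost every $x$ lies in the relative interior of $C_z$. By Fubini's theorem this holds for almost every $z$. (We may restrict to points where $\beta$ is unique. The exceptional set is then a projection of a Borel set, hence measurable.)

Take such a $z$ which also satisfies (1). Suppose $\gamma_1,\gamma_2\in{\mathcal F}$ and $\gamma_1(0)=\gamma_2(0)=y$. There are $\gamma_3\in{\mathcal F}$ and $t\in(0,1)$ with $x=ty+(1-t)\gamma_3(0)$. Then $t\gamma_1+(1-t)\gamma_3$ and $t\gamma_2+(1-t)\gamma_3$ both equal $\gamma_z$, so $\gamma_1=\gamma_2$. Thus $\gamma\mapsto\gamma(0)$ is injective on the convex set ${\mathcal F}$, and its inverse extends to an affine map.
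\end{proof}

Let $\sigma$ be the image of normalized Lebesgue measure on $\Omega$ under $(x,\xi)\mapsto(x,\xi/h(x,\xi))$. It is a probability measure on $\{h=1\}$ with $x$-marginal $\mu_{eq}(H)$. Rescaling $\xi$ does not affect Lemma \ref{face}, so that lemma holds $\sigma$-almost everywhere, and $\sigma_H$ is the image of $\sigma$ under $z\mapsto\gamma_z$.

If ${\bf n}$ is the outer unit normal and $dS$ the surface measure on $\partial\Omega_x$, then $d\sigma=(n-1)!\,(2\pi)^{-n}(\xi\cdot{\bf n})\,dS\,dx$ and $\nabla_\xi h={\bf n}/(\xi\cdot{\bf n})$. By the divergence theorem,
\begin{equation}\label{div}
-\frac{(n-1)!}{(2\pi)^n}\,\nabla_\xi{\bf 1}_\Omega=\gamma_z'(0)\,\sigma
\end{equation}
as distributions on $\RR^{2n}$.

We also need to know how much mass lies near $\partial H$. The exponent $1/2$ below is exactly what the proof of Theorem \ref{rakh} requires.

\begin{lemma}\label{edge}
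There is $C=C(H)$ such that $\mu_{eq}(H)(\{x:\dist(x,\partial H)<\epsilon\})\leq C\sqrt\epsilon$ for all $\epsilon>0$.
\end{lemma}

\begin{proof}
Assume $0\in H^o$. It suffices to bound the mass of $H\setminus(1-\epsilon)H$ for small $\epsilon$. Put $H':=(1-2\epsilon)H$. The formula of Berman and Boucksom for the transfinite diameter (\cite{BB}; cf., \cite{BL}, Section 5) gives
$$\log\frac{\bar\delta(H)}{\bar\delta(H')}=\frac1{n+1}\sum_{j=0}^n\int_{\CC^n}(V_{H'}-V_H)\,(dd^cV_{H'})^j\wedge(dd^cV_H)^{n-j}.$$
By homogeneity the left side equals $-\frac n{n+1}\log(1-2\epsilon)$. Every term on the right is nonnegative. Keeping only $j=0$, we get $\int V_{H'}\,d\mu_{eq}(H)\leq C\epsilon$.

If $x\notin(1-\epsilon)H$, there is a real linear function $L$ with $\max_HL=1$ and $L(x)>1-\epsilon$. We have $L\geq-C_0$ on $H$, where $C_0$ depends only on $H$. Hence
$$V_{H'}(x)\geq V_{[-C_0,\,1-2\epsilon]}(L(x))\geq\sqrt\epsilon/C,$$
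and Chebyshev's inequality finishes the proof.
\end{proof}

\section{Polynomials in phase space.}\label{sec:wave}

Because of (\ref{ET}), the map $u\mapsto(ue^{-g_d}\sqrt{\nu'},\,ue^{-g_d})$ identifies $L^2(\nu_d)$ with $L^2(H,dx)\oplus L^2(\nu_{sing})$, and it commutes with $X$. Fix a real function $\varphi\in C_c^\infty(\RR^n)$, supported in the unit ball, with $\int\varphi^2=1$. Put $\rho:=d^{-2/3}$. For $z=(x,\xi)\in\RR^{2n}$ define
$$\varphi_z(y):=\rho^{-n/2}\varphi\Bigl(\frac{y-x}\rho\Bigr)e^{id\,\xi\cdot(y-x)},\qquad e_z:=(\varphi_z|_H,0)\in L^2(\nu_d).$$
By Plancherel's theorem,
\begin{equation}\label{planch}
\Bigl(\frac d{2\pi}\Bigr)^n\int_{\RR^{2n}}|\langle u,e_z\rangle|^2dz\leq\|u\|^2.
\end{equation}
The same inequality holds if $\varphi$ is replaced by any function of $L^2$ norm at most one.

\begin{lemma}\label{packet}
Let $z=(x,\xi)\in\Omega$ with $\xi\neq0$. There are polynomials $p_d$ with $\limsup_{d\to\infty}(\deg p_d)/d<1$ such that
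$$p_de^{-g_d}=(1+o(1))\varphi_z+o(1)\quad\hbox{uniformly on }H.$$
\end{lemma}

\begin{proof}
We take for $p_d$ a product of three factors, which produce the oscillation, the weight and the profile.

For the first factor, use Lemma \ref{cert} to define
$$\Phi(y,\zeta):=\sum_j(1-\cos\theta_j)\,\ell_j(y)\,\frac{e^{i\theta_j}+\zeta}{e^{i\theta_j}-\zeta},\qquad|\zeta|<1.$$
This function is affine in $y$, and $\re\Phi\geq0$ for $y\in H$. By (\ref{rel}), $\Phi(y,0)$ does not depend on $y$. Hence
$$G(y,\zeta):=e^{-d\,\Phi(y,\zeta)}=\sum_{k\geq0}G_k(y)\zeta^k\quad\hbox{with }G_k\in{\mathcal P}_k,$$
and $|G|\leq1$ for $y\in H$. For real $\theta$ near $0$,
\begin{align*}
-\Phi(y,e^{i\theta})&=i\sum_j(1-\cos\theta_j)\ell_j(y)\cot\frac{\theta_j-\theta}2\\
&=i\sum_j\sin\theta_j\,\ell_j(y)+i\theta\sum_j\ell_j(y)+O(\theta^2).
\end{align*}
By (\ref{rel}), $G(y,1)$ is a unimodular constant times $e^{-id\,\xi\cdot(y-x)}$. Also, for fixed $t\in\RR$,
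$$G(y,e^{it/d})/G(y,1)\to e^{ith(z)}\quad\hbox{uniformly for }|y-x|\leq\rho.$$
Since $h(z)<1$, we can choose $\kappa\in C_c^\infty((-\infty,1))$ with $\kappa(h(z))=1$. Write $\kappa(u)=\int\check\kappa(t)e^{itu}dt$. Then
$$\sum_{k\geq0}\kappa(k/d)\,G_k(y)=\int_\RR\check\kappa(t)\,G(y,e^{it/d})\,dt,\qquad y\in H,$$
as one sees by first inserting a radius less than one. The left side is a polynomial of degree at most $t_0d$, for a fixed $t_0<1$. The right side is bounded on $H$ by $\int|\check\kappa|$. By dominated convergence it equals $G(y,1)(1+o(1))$ for $|y-x|\leq\rho$. Conjugating and multiplying by a unimodular constant, we obtain polynomials $p_d^{(1)}$, uniformly bounded on $H$, which equal $e^{id\,\xi\cdot(y-x)}+o(1)$ for $|y-x|\leq\rho$.

For the second factor, let $K_d:=n\|\tilde g_d\|_{C^2(H)}=o(d)$ and
$$q_d(y):=\tilde g_d(x)+\nabla\tilde g_d(x)\cdot(y-x)-K_d|y-x|^2.$$
On $H$ we have $0\leq\tilde g_d-q_d\leq2K_d|y-x|^2$ and $|q_d|\leq CK_d$. Choose integers $N_d\to\infty$ with $K_d=o(N_d)$ and $N_d=o(d)$. Then
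$$p_d^{(2)}:=\sum_{j\leq N_d}q_d^j/j!=(1+o(1))\,e^{q_d}\quad\hbox{uniformly on }H.$$
So $p_d^{(2)}e^{-g_d}$ is uniformly bounded on $H$. Since $d\rho^2\to0$, it equals $1+o(1)$ for $|y-x|\leq\rho$.

Finally, by Jackson's theorem on a cube containing $H$, the function $\varphi((y-x)/\rho)$ can be approximated on $H$ by a polynomial of degree at most $d^{5/6}$, with error $O((d^{5/6}\rho)^{-N})=O(d^{-N/6})$ for every $N$. Let $p_d^{(3)}$ be $\rho^{-n/2}$ times this polynomial. The product $p_d^{(1)}p_d^{(2)}p_d^{(3)}$ has the required properties.
\end{proof}

\begin{proposition}\label{weyl}
For each fixed $k\in\ZZ$, the functions $m_{d,k}(z):=\|P_{d+k}e_z\|^2$ converge to ${\bf 1}_\Omega$ in $L^1(\RR^{2n})$.
\end{proposition}

\begin{proof}
For almost every $x\in H^o$ we have $0<\nu'(x)<\infty$ and
$$\int_{|y-x|\leq\rho}|\nu'(y)-\nu'(x)|\,dy+\nu_{sing}(\{|y-x|\leq\rho\})=o(\rho^n).$$
If $z=(x,\xi)\in\Omega$ with such an $x$ and $\xi\neq0$, the polynomials of Lemma \ref{packet} satisfy $\|\nu'(x)^{-1/2}p_d-e_z\|\to0$ in $L^2(\nu_d)$. Hence $m_{d,k}\to1$ almost everywhere on $\Omega$. On the other hand $0\leq m_{d,k}\leq1$, and by (\ref{planch}) and (\ref{blmr}),
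$$\int m_{d,k}\,dz\leq(2\pi/d)^ns(d+k)\to\vol(\Omega).$$
The result follows.
\end{proof}

\section{Proof of Theorem \ref{rakh}.}\label{sec:proof}

Conjugating $X$ by the unitary operator $\sum_ke^{ik\theta}\Pi_k$ gives an ``operator ellipse''
$$X(\theta):=B+e^{i\theta}A+e^{-i\theta}A^*.$$
For each $\theta$ its components commute. Comparing coefficients of $e^{2i\theta}$ and of $e^{i\theta}$ in the commutators, we find
\begin{equation}\label{comm}
[A_l,A_m]=0,\qquad[A_l,B_m]=[A_m,B_l].
\end{equation}
The operator ellipse is inscribed in $H$, in the sense that
\begin{equation}\label{pos}
\ell(X(\theta))\geq0\quad\hbox{for every affine function }\ell\geq0\hbox{ on }H.
\end{equation}
Any identity between affine functions of $(b,c,\bar c)$ remains true when we substitute $(B,A,A^*)$.

\begin{proof}[Proof of Theorem \ref{rakh}]
It suffices to show that every sequence of degrees has a subsequence along which (\ref{mainlim}) holds. There are five steps.

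\vskip6pt
\noindent{\bf Step 1}: {\sl Along a subsequence, we attach to $\sigma$-almost every $z=(x,\xi)$ a limit of the recurrence, together with a solution $\psi$ of $X\psi=x\psi$ whose flux is $\gamma_z'(0)$.}
\vskip6pt

Put $F_k:=\Pi_{d+k}$ and $F^{(m)}:=\sum_{|k|\leq m}F_k$. Regard $A_l$, $B_l$ and $F_k$ as bounded sequences of operators indexed by $d$, and let $\fA$ be the unital $C^*$-algebra which they generate. It is separable, and (\ref{comm}) and (\ref{pos}) hold in it. Let $\fA_m:=F^{(m)}\fA F^{(m)}$ and $\fA_\infty:=\bigcup_m\fA_m$. Since $AF_k=F_{k+1}A$ and $BF_k=F_kB$, multiplication by a generator or its adjoint preserves $\fA_\infty$.

For $Y\in\fA_m$ define a measure on $\RR^{2n}$ by
$$\mu_d[Y]:=\frac1r\Bigl(\frac d{2\pi}\Bigr)^n\langle Ye_z,e_z\rangle\,dz.$$
Then $|\mu_d[Y]|\leq\|Y\|\,\mu_d[F^{(m)}]$. If $Y\geq0$, then $\mu_d[Y]$ is positive, and by (\ref{planch}) its mass is at most $r^{-1}\tr Y$. Also $r^{-1}\tr F_k\to1$. By separability we may pass to a subsequence along which, for every $Y\in\fA_\infty$, the measures $\mu_d[Y]$ converge vaguely to a measure $\mu[Y]$ and the numbers $r^{-1}\tr Y$ converge to a limit $\tau(Y)$.

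These measures have two properties. First, $(X_l-x_l)e_z$ is $\rho$ times the vector built like $e_z$ from $y_l\varphi(y)$. By (\ref{planch}) and the Cauchy--Schwarz inequality, the total variation of $\mu_d[YX_l]-x_l\mu_d[Y]$ is at most $\rho/r$ times the trace norm of $Y$, which is $O(\rho)$. Hence
\begin{equation}\label{eigenmeas}
\mu[YX_l]=x_l\,\mu[Y].
\end{equation}
Second, let $J_k:=i(AF_k-F_kA^*)=-i[P_{d+k},X]$. Since $\nabla_\xi e_z=id(X-x)e_z$, we have $\langle J_ke_z,e_z\rangle=-d^{-1}\nabla_\xi m_{d,k}(z)$. Proposition \ref{weyl} and (\ref{div}) give
\begin{equation}\label{fluxmeas}
\mu[J_k]=\gamma_z'(0)\,\sigma\quad\hbox{for every }k\in\ZZ.
\end{equation}

Let $\omega_z(Y)$ be the density of the part of $\mu[Y]$ which is absolutely continuous with respect to $\sigma$. Choose these densities first for $Y$ in increasing countable dense subspaces (over ${\mathbb Q}(i)$) of the $\fA_m$, containing the units $F^{(m)}$. Then extend by continuity, using $|\omega_z(Y)|\leq\|Y\|\,\omega_z(F^{(m)})$. This inequality also shows that, for $\sigma$-almost every $z$, the functional $\omega_z$ is positive on $\fA_\infty$. We have
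\begin{equation}\label{mass}
\int\omega_z(Y)\,d\sigma\leq\tau(Y)\ \hbox{ if }Y\geq0,\qquad\tau(F_k)=1.
\end{equation}

For such a $z$, let $\cK$ be the Hilbert space obtained from $\fA_\infty$ and the form $\omega_z(Y_2^*Y_1)$. Left multiplication gives a representation of $\fA$ on $\cK$, which we write with the same letters. We have $\cK=\bigoplus_{k\in\ZZ}\cK_k$ with $\cK_k:=F_k\cK$. Let $\psi_k\in\cK_k$ be the class of $F_k$, and let $\psi:=(\psi_k)_{k\in\ZZ}$. This sequence need not be square summable. However, $A$, $B$ and $A^*$ shift the index by $1$, $0$ and $-1$, so they act on all sequences. For $Y\in\fA_\infty$ we have $\omega_z(Y)=\sum_{k,k'}\langle Y\psi_{k'},\psi_k\rangle$. Thus (\ref{eigenmeas}), (\ref{fluxmeas}) and (\ref{mass}) become
\begin{equation}\label{three}
X\psi=x\psi,\qquad-2\im\langle A\psi_k,\psi_{k+1}\rangle=\gamma_z'(0),\qquad\int u_k\,d\sigma\leq1,
\end{equation}
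where $u_k(z):=\|\psi_k\|^2=\omega_z(F_k)$.

\vskip6pt
\noindent{\bf Step 2}: {\sl With $\ell_j,\theta_j$ as in Lemma \ref{cert}, put $R_j:=\ell_j(X(\theta_j))\geq0$. For $\sigma$-almost every $z$ we have $R_j\psi=0$ for all $j$ and $u_k=1$ for all $k$.}
\vskip6pt

Since $h(z)=1$, (\ref{Rdef}) and (\ref{Rsum}) give
\begin{equation}\label{Rop}
\sum_jR_j=1+\beta\cdot(X-x)-i\,\xi\cdot(A-A^*).
\end{equation}
By (\ref{three}), $\sum_ku_k/(1+k^2)<\infty$ almost everywhere. Hence $\chi\psi:=(\chi_k\psi_k)$ lies in $\cK$ for every exponentially decaying real sequence $\chi$. Let $v_k:=\re\langle A\psi_k,\psi_{k+1}\rangle\in\RR^n$. The equation $X\psi=x\psi$ gives $\langle(B-x)\psi_k,\psi_k\rangle=-v_k-v_{k-1}$, and so
$$\langle(X-x)\chi\psi,\chi\psi\rangle=-\sum_k(\chi_{k+1}-\chi_k)^2v_k.$$
The flux identity in (\ref{three}), together with $\xi\cdot\gamma_z'(0)=1$, gives
$$\langle i\,\xi\cdot(A-A^*)\chi\psi,\chi\psi\rangle=\sum_k\chi_k\chi_{k+1}=\sum_k\chi_k^2-\frac12\sum_k(\chi_{k+1}-\chi_k)^2.$$
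Insert these in (\ref{Rop}) and use (\ref{beta}). We obtain the basic inequality
\begin{equation}\label{basic}
0\leq\sum_j\langle R_j\chi\psi,\chi\psi\rangle\leq D(\chi)+I\,\Theta(\chi),
\end{equation}
where $I=I(z):=C/\dist(x,\partial H)$ and
$$D(\chi):=\sum_k\chi_k^2(u_k-1),\qquad\Theta(\chi):=\sum_k(\chi_{k+1}-\chi_k)^2(1+u_k+u_{k+1}).$$
Here and below, $C$ denotes constants depending only on $H$. By (\ref{three}), $\int D(\chi)\,d\sigma\leq0$. If $I$ were integrable, we could finish by letting $\chi\to1$. But Lemma \ref{edge} gives only $\sigma(\{I>t\})\leq Ct^{-1/2}$, and hence
\begin{equation}\label{weak}
\int\min(I,L)\,d\sigma\leq C\sqrt L\quad\hbox{for all }L>0.
\end{equation}
We therefore use (\ref{basic}) twice.

For integers $M\geq1$ let $\chi^M_k:=e^{-|k|/M}$, and write $D_M:=D(\chi^M)$ and $\Theta_M:=\Theta(\chi^M)$. Let $D_M^\pm$ be the positive and negative parts of $D_M$. We have $\sum_k(\chi_k^M)^2\leq2M$, and $|\chi^M_{k+1}-\chi^M_k|\leq eM^{-1}\min(\chi^M_k,\chi^M_{k+1})$. Therefore
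\begin{equation}\label{theta}
D_M^-\leq2M,\qquad\Theta_M\leq CM^{-2}(M+D_M^+).
\end{equation}
With (\ref{basic}) this gives
\begin{equation}\label{first}
D_M^-\leq CM^{-1}\min(I,M^2).
\end{equation}
By (\ref{weak}), $\int D_M^+\,d\sigma\leq\int D_M^-\,d\sigma\leq C$. By Fatou's lemma, $\Delta:=\liminf_{M\to\infty}D_M^+$ is $\sigma$-integrable. For almost every $z$ we can choose a sequence $M'\to\infty$ along which $D_{M'}^+\to\Delta<\infty$. By (\ref{theta}), $\Theta_{M'}\to0$ along it.

Now fix $t\in(0,1)$ and $M$. For $M'\geq M$, apply (\ref{basic}) to $\chi:=((\chi^{M'})^2+t(\chi^M)^2)^{1/2}$. Since $\chi\geq\chi^{M'}\geq\chi^M$,
$$|\chi_{k+1}-\chi_k|=\frac{|\chi_{k+1}^2-\chi_k^2|}{\chi_{k+1}+\chi_k}\leq|\chi^{M'}_{k+1}-\chi^{M'}_k|+t\,|\chi^M_{k+1}-\chi^M_k|.$$
Hence $0\leq D_{M'}+tD_M+2I\Theta_{M'}+2t^2I\Theta_M$. Letting $M'\to\infty$ and using (\ref{theta}), we obtain
\begin{equation}\label{second}
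D_M^-\leq\Delta/t+CtI/M.
\end{equation}

We integrate $D_M^-$ over three regions. On $\{I\leq tM^2\}$ the integral is at most $C\sqrt t$, by (\ref{first}) and (\ref{weak}). On $\{I>M^2/t\}$ it is at most $2M\sigma(\{I>M^2/t\})\leq C\sqrt t$. On the remaining region, (\ref{second}) and (\ref{weak}) bound it by
$$\frac1t\int_{\{I>tM^2\}}\Delta\,d\sigma+C\sqrt t.$$
The last integral tends to zero as $M\to\infty$. Since $t$ is arbitrary, $\int D_M^-\,d\sigma\to0$. Then also $\int D_M^+\,d\sigma\to0$, and so $\Delta=0$ almost everywhere.

Now (\ref{basic}) shows that $\langle R_j\chi^{M'}\psi,\chi^{M'}\psi\rangle\to0$. Since $R_j$ is bounded and nonnegative, $R_j\chi^{M'}\psi\to0$ in $\cK$. Looking at one component at a time, we conclude that $R_j\psi=0$. By (\ref{Rop}), $\psi=i\,\xi\cdot(A-A^*)\psi$. Pairing the $k$-th component with $\psi_k$ and using (\ref{three}), we get
$$u_k=-\xi\cdot\im\bigl(\langle A\psi_{k-1},\psi_k\rangle+\langle A\psi_k,\psi_{k+1}\rangle\bigr)=1.$$

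In the next two steps we fix $z$ for which these conclusions and those of Lemma \ref{face} hold, and we write $\gamma_z=(b_z,c_z)$.

\vskip6pt
\noindent{\bf Step 3}: {\sl There is a linear combination $T$ of $A_1,\dots,A_n$ with $T\psi=T^*\psi=\psi$ and $\|T^m\|\leq2$ for all $m\geq1$.}
\vskip6pt

Put
$$\lambda:=\sum_j(1-\cos\theta_j)\ell_j(x)>0,\qquad\eta:=-\frac2\lambda\sum_j(1-\cos\theta_j)e^{i\theta_j}\nabla\ell_j,$$
and $T:=\eta\cdot A$. For every ellipse $\gamma=(b,c)$ we have
\begin{align}
\sum_j(1-\cos\theta_j)\,\ell_j(\gamma(\theta_j))&=\lambda\bigl(1-\re(\eta\cdot c)\bigr),\label{id1}\\
\sum_j\sin\theta_j\,\ell_j(\gamma(\theta_j))&=\sum_j\sin\theta_j\,\ell_j(\gamma(0))+\lambda\im(\eta\cdot c).\label{id2}
\end{align}
Indeed, (\ref{id1}) follows from the first expression in (\ref{ell}) and the last relation in (\ref{rel}). For (\ref{id2}), use the second expression in (\ref{ell}), with $\gamma'(0)=-2\im c$ and $\gamma''(0)=-2\re c$, and note that by (\ref{rel})
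$$\sum_j\sin^2\theta_j\,\nabla\ell_j=-\frac\lambda2\re\eta,\qquad\sum_j\sin\theta_j(1-\cos\theta_j)\nabla\ell_j=-\frac\lambda2\im\eta.$$

Since $\cE$ is invariant under $c\mapsto e^{it}c$, (\ref{id1}) shows that $|\eta\cdot c|\leq1$ on $\cE$. At $\gamma_z$ the left sides of (\ref{id1}) and (\ref{id2}) vanish. Hence $\eta\cdot c_z=1$ and $\sum_j\sin\theta_j\,\ell_j(x)=0$.

Now substitute the operator ellipse. From (\ref{id1}) and (\ref{id2}),
\begin{equation}\label{ReT}
\lambda(1-\re T)=\sum_j(1-\cos\theta_j)R_j,\qquad\lambda\im T=\sum_j\sin\theta_j\,\bigl(R_j-\ell_j(X)\bigr).
\end{equation}
By Step 2 and $X\psi=x\psi$, we get $(\re T)\psi=\psi$ and $(\im T)\psi=0$. So $T\psi=T^*\psi=\psi$.

Substituting $X(\cdot+t)$ in (\ref{id1}) and using (\ref{pos}), we see that $\re(e^{it}T)\leq1$ for all real $t$. Thus $T$ has numerical radius at most one. By Berger's power inequality (cf., \cite{Pe}), so has $T^m$, and therefore $\|T^m\|\leq2$.

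\vskip6pt
\noindent{\bf Step 4}: {\sl We have $A\psi=c_z\psi$, $A^*\psi=\bar c_z\psi$ and $B\psi=b_z\psi$.}
\vskip6pt

We first prove this in the mean. Fix a free ultrafilter ${\mathcal U}$ on the positive integers. For bounded sequences $\phi,\phi'\in\prod_k\cK_k$ put
$$\langle\phi,\phi'\rangle_*:=\lim_{M\to{\mathcal U}}\frac1{2M+1}\sum_{|k|\leq M}\langle\phi_k,\phi'_k\rangle.$$
Let $\cK_*$ be the Hilbert space obtained by dividing out the null vectors and completing. By Step 2, $\psi$ is a unit vector of $\cK_*$. The operators $A_l$, $B_l$ and $A_l^*$ act boundedly on $\cK_*$, with the same adjoints and algebraic relations. Truncating a bounded sequence to $|k|\leq M$ changes the sums above by $O(1)$, so (\ref{pos}) holds on $\cK_*$ as well.

Let $N:=\ker(1-T)\subset\cK_*$, so that $\psi\in N$. If $\phi\in N$ or $\phi\in\ker(1-T^*)$, then $\langle(1-\re T)\phi,\phi\rangle_*=0$. By (\ref{ReT}) and $R_j\geq0$, this gives $R_j\phi=0$ for all $j$, and then $(\re T)\phi=\phi$. Hence
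$$N=\ker(1-T^*),\qquad R_jN=0.$$
Since the $A_l$ commute with $T$, it follows that $N$ is invariant under every $A_l$ and every $A_l^*$. The relation $R_jN=0$ then shows that $N$ is invariant under $\nabla\ell_j\cdot B$ for each $j$, and so under $\eta\cdot B$. For $\phi\in N$, (\ref{comm}) gives
$$(T-1)B_m\phi=[T,B_m]\phi=[A_m,\eta\cdot B]\phi\in N.$$
But the range of $T-1$ is orthogonal to $\ker(T^*-1)=N$. Hence $(T-1)B_m\phi=0$. Thus $N$ is invariant under all of $A$, $B$ and $A^*$.

For a unit vector $\phi\in N$, consider the ellipse $\gamma_\phi(\theta):=\langle X(\theta)\phi,\phi\rangle_*$. It lies in $\cE$ by (\ref{pos}), and $R(\gamma_\phi)=\sum_j\langle R_j\phi,\phi\rangle_*=0$. By Lemma \ref{face}(2),
$$\langle A\phi,\phi\rangle_*=\Lambda(\langle X\phi,\phi\rangle_*)=\langle\Lambda(X)\phi,\phi\rangle_*.$$
Both $A$ and $\Lambda(X)$ preserve $N$, so they agree on $N$, and so do their adjoints. Since $X\psi=x\psi$ and $\Lambda(x)=c_z$, the bounded sequences
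$$\phi^+:=(A_l-c_{z,l})\psi,\qquad\phi^-:=(A_l^*-\bar c_{z,l})\psi$$
are null vectors of $\cK_*$.

Finally, by Step 3 and (\ref{comm}), we have $T\phi^+=\phi^+$ and $T^*\phi^-=\phi^-$ as sequences. Hence
$$\|\phi^+_k\|\leq2\|\phi^+_{k-m}\|\quad\hbox{and}\quad\|\phi^-_k\|\leq2\|\phi^-_{k+m}\|\quad\hbox{for all }m\geq1.$$
If one component of $\phi^\pm$ were nonzero, the mean square of $\phi^\pm$ would be positive. So $\phi^\pm=0$. The formula for $B\psi$ follows from $B=X-A-A^*$.

\vskip6pt
\noindent{\bf Step 5}: {\sl Conclusion.}
\vskip6pt

By (\ref{mass}), the functional $Y\mapsto\tau(Y)-\int\omega_z(Y)\,d\sigma$ is positive on each $\fA_m$. By Step 2 it vanishes at the unit $F^{(m)}$, so it is zero. By Steps 2 and 4,
$$\omega_z\bigl(F_k\,q(A,B,A^*)\bigr)=\bigl\langle(q(A,B,A^*)\psi)_k,\psi_k\bigr\rangle=q(c_z,b_z,\bar c_z).$$
Integrating with respect to $\sigma$ gives (\ref{mainlim}).
\end{proof}

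\begin{remark}
If a monomial $q$ contains different numbers of $A$'s and $A^*$'s, the trace in (\ref{mainlim}) is zero. Hence $\sigma_H$ is invariant under the rotations $\gamma\mapsto\gamma(\cdot+t)$. This is Liouville's theorem for the Hamiltonian $h$, which in general is not $C^1$.
\end{remark}

\section{Fluctuations and the relation with $W(\mu)$.}\label{sec:app}

Write $\Var_d(f)$ for the variance of $S_d(f)$ in the ensemble built from $\nu_d$. The ensemble is determinantal, and its kernel $K_d$ is that of $P_d$. Hence (cf., \cite{So})
\begin{equation}\label{var}
\Var_d(f)=\|(1-P_d)fP_d\|_{HS}^2=\frac12\iint(f(x)-f(y))^2K_d(x,y)^2\,d\nu_d(x)\,d\nu_d(y).
\end{equation}
Consider the symmetric measure
$$d\kappa_d:=\frac1{2r}|x-y|^2K_d(x,y)^2\,d\nu_d(x)\,d\nu_d(y)$$
on $H\times H$. Its mass is $r^{-1}\sum_l\|A_l\Pi_d\|^2_{HS}\leq C(H)$. Consequently, whatever the weight $g_d$,
\begin{equation}\label{unif}
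\Var_d(f)\leq C(H)\,{\rm Lip}(f)^2\,r.
\end{equation}
Let $\kappa$ be the image under $(\gamma,\theta,\theta')\mapsto(\gamma(\theta),\gamma(\theta'))$ of the finite measure
$$\frac12\,\frac{|\gamma(\theta)-\gamma(\theta')|^2}{|e^{i\theta}-e^{i\theta'}|^2}\,\frac{d\theta\,d\theta'}{(2\pi)^2}\,d\sigma_H(\gamma).$$
It puts no mass on the diagonal. By Douglas' formula for the $H^{1/2}$ norm,
\begin{equation}\label{doug}
\cD_H(f)=\int\frac{(f(x)-f(y))^2}{|x-y|^2}\,d\kappa(x,y).
\end{equation}

\begin{proposition}\label{varprop}
Under the hypotheses of Theorem \ref{rakh}, $\kappa_d\to\kappa$ weak-*, and $r^{-1}\Var_d(f)\to\cD_H(f)$ for every real Lipschitz function $f$.
\end{proposition}

\begin{proof}
First let $f$ be a real polynomial. Expand $f(A+B+A^*)=\sum_jf_j(A,B,A^*)$, where $f_j$ collects the monomials with $j$ more $A$'s than $A^*$'s. Then $f_j(c,b,\bar c)=\widehat{f\circ\gamma}(j)$. By (\ref{var}) and Theorem \ref{rakh},
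$$\frac1r\Var_d(f)=\sum_{j\geq1}\ \sum_{-j<k\leq0}\frac1r\tr(\Pi_{d+k}f_j^*f_j)\to\cD_H(f),$$
the sum being finite.

Every symmetric polynomial on $H\times H$ which vanishes on the diagonal is a linear combination of products $(f(x)-f(y))(g(x)-g(y))$ with $f,g$ real polynomials. Apply this to $|x-y|^2p(x,y)$ with $p$ symmetric. By polarization, (\ref{var}) and (\ref{doug}), we get $\int p\,d\kappa_d\to\int p\,d\kappa$. The measures are symmetric, so $\kappa_d\to\kappa$ weak-*.

If $f$ is Lipschitz, the integrand in (\ref{doug}) is bounded, and it is continuous off the diagonal, which is a $\kappa$-null set. Hence its integrals converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
The first assertion is the case $g_d\equiv0$ of Proposition \ref{varprop}. Put
$$L_d(t):=\log\EE\exp\bigl(t\,[S_d(f)-\EE S_d(f)]\bigr).$$
Then $L_d(0)=L_d'(0)=0$, and $L_d''(t)$ is the variance of $S_d(f)$ in the ensemble built from $e^{tf}\nu$. By Taylor's formula,
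$$L_d(t_d)=t_d^2\int_0^1(1-u)\,L_d''(ut_d)\,du.$$
For fixed $u$, the sequence $g_d:=-ut_df/2$ is slowly varying. This is clear if $f\in C^2$ and $t_d=o(d)$. If $f$ is Lipschitz and $t_d=o(\sqrt d)$, extend $f$ to a Lipschitz function on $\RR^n$ and mollify it at scale $d^{-1/2}$. By Proposition \ref{varprop}, $r^{-1}L_d''(ut_d)\to\cD_H(f)$. The bound (\ref{unif}) and dominated convergence give (\ref{mgf}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{hess}]
Let $\nu$ be normalized Lebesgue measure on $H$, and put $\Psi(t):=\log\bar\delta^{w_t}(H)$. This measure satisfies the weighted Bernstein-Markov property for every continuous weight, so (cf., \cite{BL}, \cite{BB})
$$\frac1{2ds}\log\int_{H^s}|VDM_d({\bf a})|^2e^{-2dtS_d(f)}\,d\nu(a_1)\cdots d\nu(a_s)\to\Psi(t).$$
Averaging (\ref{layer}) over the degrees gives $s^{-1}\EE S_d(f)\to\int f\,d\mu_{eq}(H)$. Hence, for each $t$,
$$\frac{L_d(-2dt)}{2ds}\to\Psi(t)-\Psi(0)+t\int f\,d\mu_{eq}(H).$$
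Given nonzero numbers $t_j\to0$, choose an increasing sequence $d_j$ so that the two sides differ by $o(t_j^2)$ at $(d,t)=(d_j,t_j)$. Since $d_jt_j=o(d_j)$ and $dr/s\to n$, (\ref{mgf}) shows that the left side is $nt_j^2\cD_H(f)+o(t_j^2)$. This proves the first formula.

Let $\mu_t:=\mu_{eq}(H,tf)$. By (\ref{BLthm}), for all real $u$,
$$\log W(\mu_t)=\Psi(t)+t\int f\,d\mu_t\leq\Psi(u)+u\int f\,d\mu_t.$$
Take $u=(1\pm\epsilon)t$, insert the expansion of $\Psi$, and let $t\to0$ and then $\epsilon\to0$. We find
$$t\int f\,d(\mu_t-\mu_0)=-2nt^2\cD_H(f)+o(t^2),$$
and the second formula follows.
\end{proof}

\section{Final comments.}\label{sec:finalcom}

Two examples show how the variance depends on the shape of $H$. For the cube $[-1,1]^n$ we have $h(x,\xi)=\sum_l|\xi_l|\sqrt{1-x_l^2}$. The random ellipse is $\gamma_l(\theta)=\cos(\theta+\theta_l)$, with independent uniform phases $\theta_l$. If $\tilde f(\theta_1,\dots,\theta_n):=f(\cos\theta_1,\dots,\cos\theta_n)$, then
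$$\cD_H(f)=\frac12\sum_{m\in\ZZ^n}|m_1+\cdots+m_n|\,|\hat{\tilde f}(m)|^2.$$
This is the total degree counterpart of the formula in \cite{BH}, and it holds without any product structure on $\nu$. For the unit ball, $h(x,\xi)^2=|\xi|^2-(x\cdot\xi)^2$, and the random ellipse is the projection to $\RR^n$ of a uniformly distributed great circle of $S^n$.

Proposition \ref{varprop} also describes the reproducing kernel away from the diagonal. There $r^{-1}K_d(x,y)^2d\nu(x)d\nu(y)$ converges to $2|x-y|^{-2}\kappa$. Thus long range correlations are carried by the extremal ellipses, and they do not depend on $\nu$.

Convexity cannot simply be dropped, even for $n=1$. For $0<\alpha<1$, the Jacobi matrix with zero diagonal and off-diagonal entries alternating between $(1+\alpha)/2$ and $(1-\alpha)/2$ has a spectral measure with positive density on $[-1,-\alpha]\cup[\alpha,1]$. For that measure $\Var S_d(x)$ alternates between two values.

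Finally, our weights $e^{-2g_d}$ have $g_d=o(d)$. We have not treated external fields $g_d=dQ$ with $Q$ fixed and nonzero, nor convex sets of $\CC^n$ which do not lie in $\RR^n$. For convex $Q$ we expect analogous results, with ellipses which are extremal for a weighted problem. They would give the second variation of the energy at $\mu_{eq}(H,Q)$ as well.

\end{document}
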